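# Uniqueness of blow-ups and discreteness of frequencies in dimension three: harmonic maps into trees, optimal partitions and the Signorini problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an energy minimizing map from a three-dimensional domain into a locally finite tree has a unique tangent map at every point, and that the possible orders form a locally finite set. The same holds for spectral optimal partitions, for segregated states, and for the Signorini problem in $\mathbb R^3$. The proof rests on an epiperimetric inequality that holds at every homogeneous solution, with no classification, integrability or nondegeneracy assumption.

## 1. Introduction

For $k\ge2$ let $\Sigma=\Sigma_k=\{x\in[0,\infty)^k: x_ix_l=0 \text{ for } i\ne l\}$ be the tree with $k$ legs. Put
$$d(x,y)=\sum_i|x_i-y_i|,\qquad \hat x_i=x_i-\sum_{l\neq i}x_l .$$
A *minimizer* is a map $u\in H^1_{loc}(\Omega;\Sigma)$ that minimizes $\int|\nabla u|^2$ under compactly supported changes. Harmonic maps into locally finite simplicial trees are locally of this form.

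Given $C^1$ functions $f_i(x,s)$ with $f_i(x,0)=0$, the class $\mathcal S(\Omega;f)$ of [CTV] consists of the $u\in H^1_{loc}(\Omega;\Sigma)$ such that, for all $i$,
$$-\Delta u_i\le f_i(x,u_i),\qquad -\Delta \hat u_i\ge f_i(x,u_i)-\sum_{l\ne i}f_l(x,u_l).$$
It contains minimizers (with $f=0$) and the suitably normalized eigenfunctions of spectral optimal partitions (with $f_i=\lambda_is$) [CTV, CL, HHT].

If $u(0)=0$, set
$$H(r)=\|u(r\,\cdot)\|_{L^2(S^2)},\qquad u_r(x)=\frac{u(rx)}{H(r)},\qquad N(r)=\int_{B_1}|\nabla u_r|^2 .$$
The limit $N(0^+)$ is the *frequency*, or order, of $u$ at $0$. Subsequential limits of $u_r$ as $r\to0$ are called *blow-ups*. They are homogeneous minimizers of degree $N(0^+)$. Two basic questions are whether the blow-up is unique and whether frequencies can accumulate.

### Previous results

In dimension three and higher, uniqueness was known for special blow-ups.

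*Trees and partitions.* Points of frequency $1$ are regular [GS, CL, TT]. Ognibene and Velichkov [OV] treated triple junctions, which have frequency $3/2$. De Silva, Savin and Shahgholian [DSS] recently treated the tetrahedral cone. Discreteness of the orders is known for two-dimensional domains, even for maps into buildings. See Breiner and Dees [BD], who also discuss the obstacles in higher dimension.

*The Signorini problem.* Uniqueness is known:

- at frequency $3/2$ [ACS, FoS, GPS];
- at even frequencies [GP, CSV1] and odd frequencies [FRS, SY1];
- in $\mathbb R^3$, at half-space solutions of frequency $7/2$ [SY2];
- at almost every free boundary point [CSV2].

Frequencies below $2$ are classified [ACS], integer frequencies are isolated [CSV1, SY1], and none lie in $(2m,2m+1)$ [FrS1]. Franceschini and Savin [FrS2] constructed infinitely many frequencies in $\mathbb R^3$ that do not occur in the plane.

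### New results

We answer both questions in dimension three.

**Theorem A.** Let $u$ be either

(a) a minimizer on a smooth Riemannian 3-manifold, written in normal coordinates at a point $0$, or

(b) an element of $\mathcal S(\Omega;f)$, where $0\in\Omega\subset\mathbb R^3$.

Suppose that $u(0)=0$ and that $u$ does not vanish identically near $0$. Then, as $r\to0$, $u_r$ converges locally uniformly to a single homogeneous minimizer $P$. The sets $\{u_r=0\}$ converge locally in the Hausdorff sense to the cone $\{P=0\}$.

The same conclusions hold as $r\to\infty$ for a nonzero minimizer on $\mathbb R^3$ with $u(0)=0$ and $N$ bounded.

**Theorem B.** Every bounded interval contains only finitely many degrees of nonconstant homogeneous minimizers $\mathbb R^3\to\Sigma_k$, even when $k$ is allowed to vary.

**Corollary C.** Let $u\not\equiv0$ be a solution, even in $x_3$, of the Signorini problem with zero obstacle in $B_1\subset\mathbb R^3$. Then $u$ has a unique blow-up at every contact point. The set of admissible frequencies in $\mathbb R^3$ is locally finite.

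These results follow from an epiperimetric inequality. A *link of degree $\lambda>0$* is a map $p:S^2\to\Sigma$ with $\|p\|_{L^2}=1$ such that $r^\lambda p$ is a minimizer on $\mathbb R^3$. Put
$$W(h)=\int_{B_1}|\nabla h|^2-\lambda\int_{S^2}|h|^2 .$$
A *gauge* is a continuous nondecreasing function $\Psi$ on $[0,\infty)$ with
$$0<\Psi(t)\le\sqrt t\quad(t>0),\qquad \int_0^1\frac{dt}{\Psi(t)}<\infty .$$

**Theorem D.** For every link $p$ of degree $\lambda$ there are $\delta>0$ and a gauge $\Psi$ with the following property. Let $v\in H^1(S^2;\Sigma)$ satisfy $\|v-p\|_{L^\infty}\le\delta$, and let $z=r^\lambda v$. Then some $h\in H^1(B_1;\Sigma)$ with trace $v$ satisfies
$$W(h)\le W(z)-\Psi(|W(z)|)^2 .$$

The gauge is not explicit, and we do not claim a particular rate of convergence.

### Method

We use an epiperimetric inequality, following Focardi and Spadaro [FoS]. They write the energy near a cone as a second variation plus a nonnegative first-variation term; Lemma 2.1 is analogous. They then observe that a trace for which the epiperimetric inequality fails almost minimizes a convex auxiliary functional. This leaves finitely many degenerate directions, which they identify explicitly and exclude by orthogonality.

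For an unknown cone the last step is unavailable. We instead make the energy convex by penalizing finitely many averages, and prove a gradient inequality for the penalized minimum. That minimum is also the minimum of a *linear* problem for two-valued functions on $S^2$, and it is critical with respect to the branch points.

The difficulty is that branch points can collide, and analytic dependence fails at collisions [AFL]. We show that the dependence is nevertheless definable in an o-minimal structure. Kurdyka's inequality [K] then applies.

Finite-dimensional reduction to a gradient inequality goes back to Simon [S]. The passage from gradient inequalities to epiperimetric inequalities appears in [CSV3]. For the relation between nodal configurations and critical positions of branch points, see [NT, TW].

## 2. Preliminaries

We use the following known results.

**(F1) Compactness** [GS, CTV, TT]. Minimizers and elements of $\mathcal S$ are locally Lipschitz. For minimizers, the interior Lipschitz constant is controlled by the energy. In the settings of Theorem A, $H(r)>0$ and $N(r)$ tends to a limit $\lambda\ge1$. Every sequence of radii tending to $0$ (respectively $\infty$) has a subsequence along which $u_r\to r^\lambda p$ locally uniformly, for some link $p$.

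**(F2) Zero sets** [CTV, HHT, TT]. A nonzero $u\in\mathcal S$ on a connected domain has a zero set of measure zero. In dimension two, the zero set is a locally finite graph with $C^1$ edges. By conformal coordinates this also applies on $S^2$.

By the strong maximum principle, at least two components of $u$ are nontrivial in every neighbourhood of a zero. So in dimension two, different components are positive on the two sides of an edge, and there are no vertices of degree $0$ or $1$. We reserve the word *vertex* for points of degree at least $3$.

**(F3) O-minimality** [DM]. "Definable" means definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. Semialgebraic maps, $\log$, and restrictions of analytic functions to compact cubes are definable. Definability is preserved by composition and by finite piecewise definitions. A definable function on $(0,1)$ is monotone near $0$.

**(F4) Kurdyka's inequality** [K, Theorem 1]. Let $Q>0$ be differentiable and definable on a bounded open set. Then there are $t_0>0$ and a positive, increasing, definable $C^1$ function $\varphi$ on $(0,t_0)$ such that $\varphi'(Q)|\nabla Q|\ge1$ wherever $Q<t_0$.

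Every gauge satisfies
$$t=o(\Psi(t))\quad(t\to0),\qquad \Psi(|s|/2)^2\le\Psi(|t|)^2+|s-t|\quad(s,t\in\mathbb R). \tag{2.1}$$
The first property holds because $t/\Psi(t)\le\int_0^t1/\Psi$. The second holds because either $|t|\ge|s|/2$ or $|s-t|\ge|s|/2$.

**Lemma 2.1.** Let $u\in\mathcal S(\Omega;f)$, where $\Omega$ is a Euclidean domain or $S^2$. Let $h\in H^1_{loc}(\Omega;\Sigma)$ equal $u$ outside a compact set, and put $\zeta_i=\hat h_i-\hat u_i$. Then
$$\int\big(|\nabla h|^2-|\nabla u|^2\big)\ge\int|\nabla d(u,h)|^2+2\sum_i\int f_i(x,u_i)\zeta_i .$$
In particular, elements of $\mathcal S(\Omega;0)$ are minimizers.

*Proof.* On $\{u_i>0\}$ we have $d(u,h)=|\zeta_i|$, and on $\{u=0\}$ we have $d(u,h)=|h|$. Hence, almost everywhere,
$$|\nabla h|^2=|\nabla u|^2+2\sum_i\nabla u_i\cdot\nabla\zeta_i+|\nabla d(u,h)|^2 .$$
The measures $m_i=\Delta u_i+f_i(x,u_i)\ge0$ lie in $H^{-1}_{loc}$ and satisfy $m_i\le\sum_{l\ne i}m_l$. They are therefore supported in $\{u=0\}$. Using quasi-continuous representatives,
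$$\sum_i\int(\nabla u_i\cdot\nabla\zeta_i-f_i\zeta_i)=-\sum_i\int\hat h_i\,dm_i=\sum_i\int h_i\,d\Big(\sum_{l\ne i}m_l-m_i\Big)\ge0.\qquad\square$$

Fix a link $p$ of degree $\lambda\ge1$, and put
$$\mu=\lambda(\lambda+1),\qquad K=\mu+1,\qquad F(g)=\int_{S^2}\big(|\nabla g|^2-\mu|g|^2\big).$$
Then $p\in\mathcal S(S^2;\mu s)$, and $F(p_i)=0$ for each $i$. We also have $|w|^2=|p|^2+2\sum_i p_i(\hat w_i-\hat p_i)+d(p,w)^2$. Lemma 2.1 thus gives
$$F(w)\ge F(d(p,w))\qquad\text{for all }w\in H^1(S^2;\Sigma). \tag{2.2}$$

For $v,w\in H^1(S^2;\Sigma)$, the pointwise geodesic from $v$ to $w$ is given by $(\gamma_t)_i=((1-t)\hat v_i+t\hat w_i)^+$. It satisfies $|\partial_t\gamma_t|=d(v,w)$ almost everywhere, and
$$F(\gamma_t)=(1-t)F(v)+tF(w)-t(1-t)F(d(v,w)). \tag{2.3}$$
To see this, partition $S^2$ according to a pair of legs containing $v(x)$ and $w(x)$. Identify the union of these legs with $\mathbb R$ and use the locality of weak gradients.

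Integration by parts in $r$ gives, for $h=r^\lambda g(r,\cdot)$,
$$W(h)=\int_0^1\Big(r^{2\lambda}F(g(r,\cdot))+r^{2\lambda+2}\|\partial_rg\|_{L^2(S^2)}^2\Big)dr. \tag{2.4}$$
In particular, $W(r^\lambda v)=F(v)/(2\lambda+1)$.

Finally, $\int_Eg^2\le|E|^{1/2}\|g\|_{L^4}^2\le C|E|^{1/2}\|g\|_{H^1}^2$ for measurable $E\subset S^2$. Hence
$$g\ne0,\quad F(g)=0\quad\Longrightarrow\quad|\{g\ne0\}|\ge cK^{-2}. \tag{2.5}$$

**Lemma 2.2.** There are open discs $D_1,\dots,D_M\subset S^2$, with disjoint closures contained in $\{p\ne0\}$, that have the following property. Put $\phi_j=|D_j|^{-1/2}1_{D_j}$. If $g\in H^1(S^2)$, and $g_j\in H^1(D_j)$ satisfy $|g_j|=|g|$ on $D_j$, then
$$F(g)+K\sum_j\Big(\int\phi_jg_j\Big)^2\ge\tfrac12\|g\|_{H^1}^2. \tag{2.6}$$

*Proof.* By (F2) and Vitali's theorem, choose finitely many such discs of radius at most $\eta$ that cover all but measure $\eta$ of $S^2$. Poincaré's inequality gives
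$$\int_{D_j}g^2\le C\eta^2\int_{D_j}|\nabla g|^2+\Big(\int\phi_jg_j\Big)^2.$$
The rest of the sphere contributes at most $C\eta^{1/2}\|g\|_{H^1}^2$ to $\int g^2$. Since $F(g)=\|g\|_{H^1}^2-K\int g^2$, it suffices to take $\eta$ small. $\square$

## 3. Definability across collisions of branch points

Let $a=(a_1,\dots,a_n)$ be distinct points of $X$, where $X$ is the unit disc $\mathbb D$ or, if $n$ is even, the sphere. Let $L_a$ be the flat real line bundle on $X\setminus a$, with structure group $\{\pm1\}$, that has holonomy $-1$ around each $a_i$. Over a connected base, isomorphisms between such bundles are unique up to a global sign.

Let $H^1(X;L_a)$ be the space of locally $H^1$ sections with $s,\nabla s\in L^2$. Points have zero capacity. Hence $|s|\in H^1(X)$, and the sections vanishing near a given finite set are dense (by truncation and logarithmic cutoffs).

Use a stereographic coordinate on $S^2$ with $\infty\in D_1$. Let $n$ be even and let $a^0\in(S^2\setminus\bigcup\overline D_j)^n$, *with repeated entries allowed*. Choose disjoint small closed discs $O_b$, centred at the distinct entries $b$ of $a^0$ and disjoint from all $\overline D_j$.

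For $a$ near $a^0$, the restriction of $L_a$ to $S^2\setminus\bigcup O_b$ is a fixed bundle. Trivialize it over each $D_j$ and put $\pi_j(s)=\int\phi_js$. For $y\in\mathbb R^M$ define
$$Q(a,y)=\min_{s\in H^1(S^2;L_a)}\big\{F(s)+K|\pi(s)-y|^2\big\}. \tag{3.1}$$
By (2.6) with $g=|s|$, the part of this functional that is quadratic in $s$ is at least $\frac12\|s\|_{H^1}^2$. So its unique critical point is its minimizer.

**Proposition 3.1.** There is a ball $O\subset\mathbb C^n$ centred at $a^0$ such that $Q$ is definable on $O^*\times\mathbb R^M$. Here $O^*$ is the set of $a\in O$ with distinct entries.

The proof occupies the rest of this section.

### 3.1. Tame families

Call a map from a definable set into a Banach space *tame* if its domain is a finite union of definable sets on each of which it has the form $G\circ g$. Here $g$ is a bounded definable map into some $\mathbb R^m$, and $G$ is real analytic on a neighbourhood of the closure of the range of $g$. The following rules follow from the definition.

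**(T1)** A map with finite-dimensional target is tame if and only if it is bounded and definable.

**(T2)** Tameness is preserved by forming tuples and by definable changes of parameter. It is preserved by composition with a map that is analytic near the closure of the range. This includes continuous multilinear operations, and inversion of operators whose inverses are uniformly bounded.

**(T3)** A map on a bounded definable set is tame if it is tame near each point of the closure of that set.

**(T4)** Suppose a tame family of bounded quadratic forms on a Hilbert space $H_1\oplus H_2$ is uniformly coercive on $H_2$. Then minimizing over $H_2$ gives a tame family on $H_1$. Indeed, the result is the Schur complement $B_{11}-B_{12}B_{22}^{-1}B_{21}$.

We also use that a uniformly bounded sequence of holomorphic functions defines a holomorphic map into $\ell^\infty$, by Cauchy's estimates.

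### 3.2. Disc energies

Put
$$V_\rho(z)=\frac{4\mu\rho^2}{(1+\rho^2|z|^2)^2},\qquad \mathcal E_\rho(s)=\int\big(|\nabla s|^2-V_\rho s^2\big)\,dx .$$
In the stereographic coordinate, $F=\mathcal E_1$. Direct computation shows that
$$\Theta(z)=\frac{\delta z+\zeta}{1-\rho^2\bar\zeta\delta z}\quad\text{satisfies}\quad (V_\rho\circ\Theta)\,|\Theta'|^2=V_{\delta\rho}\qquad(\delta>0,\ \zeta\in\mathbb C). \tag{3.2}$$

Write $4\mu x/(1+x)^2=\sum_{j\ge1}U_jx^j$. Fix $x_0\in(0,1)$ with $\sum|U_j|x_0^j\le1$. Then fix $\rho_0>0$ with $\rho_0^2\le x_0/4$ and $4\mu\rho_0^2\le1$. For $\rho\le\rho_0$, Poincaré's inequality applied to $|s|$ gives
$$\mathcal E_\rho(s)\ge\tfrac12\int_{\mathbb D}|\nabla s|^2\qquad\text{if } s\in H^1(\mathbb D;L_a),\quad s|_{\partial\mathbb D}=0. \tag{3.3}$$

Traces on a circle enclosing $n$ branch points lie in the space
$$\mathcal H_n=\Big\{\alpha=(2\pi)^{-1/2}\sum_{\nu\in\mathbb Z+n/2}\alpha_\nu e^{i\nu\vartheta}\text{ real}:\ \sum(1+|\nu|)|\alpha_\nu|^2<\infty\Big\}.$$
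Let $\Lambda_n(\rho,a)$ be the quadratic form on $\mathcal H_n$ whose value at $\alpha$ is the minimum of $\mathcal E_\rho$ over sections on $\mathbb D$ with trace $\alpha$. The sign ambiguity in the trace does not affect this form. Let
$$\mathcal C_n=\{a:\ a_i\text{ distinct},\ a_1=0,\ \max|a_i|\le1/8\}.$$

**Lemma 3.2.** For every $n\geq1$, $\Lambda_n$ is tame on $[0,\rho_0]\times\mathcal C_n$.

*Proof.* We use induction on $n$.

**Step 1: separated solutions and the case $n=1$.** For $\nu\in\{0,\frac12,1,\dots\}$ define $A_\nu(x)=\sum_jA_{\nu j}x^j$ by
$$A_{\nu0}=1,\qquad 4j(j+\nu)A_{\nu j}=-\sum_{i=1}^jU_iA_{\nu,j-i}\quad(j\ge1).$$
Then $r^\nu A_\nu(\rho^2r^2)e^{\pm i\nu\vartheta}$ solves $(\Delta+V_\rho)s=0$. Induction on partial sums gives $\sum_{j\ge1}|A_{\nu j}|x_0^j\le\frac13$. So $|A_\nu-1|\le\frac13$ on the complex disc $|x|<x_0$.

Put $m_\nu(x)=\nu+2xA_\nu'(x)/A_\nu(x)$. The sequences $A_\nu$, $1/A_\nu$ and $m_\nu-\nu$ are uniformly bounded and holomorphic on $|x|<x_0/2$. Therefore
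$$\Lambda_1(\rho,0)(\alpha)=\sum_\nu m_{|\nu|}(\rho^2)|\alpha_\nu|^2$$
is tame.

Now let $n\ge2$, and assume the lemma for fewer points.

**Step 2: several clusters.** Let $\mathcal C_n^*$ be the set of configurations of distinct points with $a_1=0$ and $\max|a_i|=1/4$. We show that $\Lambda_n$ is tame on $[0,\rho_0]\times\mathcal C_n^*$.

By (T3), it suffices to consider $\theta=(\rho,a)$ near a point $\theta^0=(\rho^0,a^0)$ of the closure. Each distinct entry $b$ of $a^0$ has multiplicity $n_b<n$. Choose disjoint closed discs $O_b\subset\mathbb D$ centred at these entries, and indices $i_b$ with $a^0_{i_b}=b$.

Let $\Theta_b^\theta$ be the map (3.2) with $\zeta=a_{i_b}$. We take $\delta\le\rho_0$ fixed and so small that $\Theta^{\theta^0}_b(\overline{\mathbb D})\subset\operatorname{int}O_b$. For $\theta$ near $\theta^0$, the preimage under $\Theta_b^\theta$ of the cluster at $b$ is a configuration $a^{(b)}\in\mathcal C_{n_b}$, once $i_b$ is listed first. It depends semialgebraically on $\theta$.

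Put $X^\theta=\mathbb D\setminus\bigcup_b\Theta_b^\theta(\overline{\mathbb D})$. Choose cutoffs $\chi_b$, supported in $\operatorname{int}O_b$ and in a small neighbourhood of $\Theta_b^{\theta^0}(\overline{\mathbb D})$, and equal to $1$ on the latter disc. For $\theta$ near $\theta^0$,
$$\Phi_\theta=\mathrm{id}+\sum_b\chi_b\cdot\big(\Theta_b^\theta\circ(\Theta_b^{\theta^0})^{-1}-\mathrm{id}\big)$$
is a diffeomorphism carrying $X^{\theta^0}$ to $X^\theta$. It depends analytically on $\theta$ in the $C^1$ norm.

Pull back the energy on $X^\theta$ by $\Phi_\theta$. This gives an analytic family $\mathcal E^{ext}_\theta$ of bounded quadratic forms on a fixed Hilbert space of $H^1$ sections over $X^{\theta^0}$. The traces on the inner circles, read in the coordinates $\Theta_b^\theta$, become fixed operators $\mathrm{tr}_b$. By (3.2), minimizing inside the small discs gives the form
$$\mathcal E_\theta^{ext}(s)+\sum_b\Lambda_{n_b}(\delta\rho,a^{(b)})(\mathrm{tr}_bs). \tag{3.4}$$
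This family is tame by the induction hypothesis. By (3.3), it is uniformly coercive on the sections vanishing on $\partial\mathbb D$. Split the space using a fixed right inverse of the outer trace. Then (T4) proves the claim.

**Step 3: the annulus.** For $a\in\mathcal C_n$ set
$$\varepsilon=4\max|a_i|\in(0,\tfrac12],\qquad \ell=\log(1/\varepsilon).$$
Then $a/\varepsilon\in\mathcal C_n^*$. The minimal energy in $\{|z|<\varepsilon\}$ is $\Lambda_n(\varepsilon\rho,a/\varepsilon)$, which is tame by Step 2.

We compute the minimal energy in $\{\varepsilon<|z|<1\}$, with outer trace $\alpha$ and inner trace $\beta$, one Fourier mode at a time. Take $\nu\ge0$; the mode $-\nu$ has the same coefficients. Write the radial profile as $\psi g$, where $\psi=r^\nu A_\nu(\rho^2r^2)$. Its energy is
$$\int_\varepsilon^1\psi^2|g'|^2\,r\,dr+\big[r\psi\psi'|g|^2\big]_\varepsilon^1 .$$
By Cauchy–Schwarz, the minimum is
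$$m_\nu(\rho^2)|\alpha_\nu|^2-m_\nu(\rho^2\varepsilon^2)|\beta_\nu|^2+\frac1{I_\nu}\left|\frac{\varepsilon^\nu\alpha_\nu}{A_\nu(\rho^2)}-\frac{\beta_\nu}{A_\nu(\rho^2\varepsilon^2)}\right|^2, \tag{3.5}$$
where
$$I_\nu=\varepsilon^{2\nu}\int_\varepsilon^1r^{-2\nu-1}A_\nu(\rho^2r^2)^{-2}\,dr .$$

Write $A_\nu^{-2}=\sum_jc_{\nu j}x^j$, so that $|c_{\nu j}|\le\frac94x_0^{-j}$. Introduce the definable parameters
$$\sigma=\sqrt\varepsilon\le2^{-1/2},\qquad \tau=\ell\sqrt\varepsilon\le2/e .$$
For $\nu>0$, termwise integration gives
$$\nu I_\nu=\sum_{j\ne\nu}c_{\nu j}\rho^{2j}\,\frac{\nu(\sigma^{4j}-\sigma^{4\nu})}{2(\nu-j)}+\nu c_{\nu\nu}\rho^{2\nu}\tau\sigma^{4\nu-1},$$
where the last term is present only for integer $\nu$.

Since $\nu/|\nu-j|\le1+2j$, the right side is holomorphic and bounded, uniformly in $\nu$, on the polydisc $|\rho|^2<x_0/2$, $|\sigma|<1$, $|\tau|<1$. For the actual parameter values we also have $\nu I_\nu\ge\frac9{32}(1-\varepsilon^{2\nu})\ge\frac9{64}$. Hence $(1/(\nu I_\nu))_{\nu>0}$ is tame in $\ell^\infty$. So are the sequences
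$$(\varepsilon^\nu)_{\nu>0}=(\sigma^{2\nu})_{\nu>0},\qquad(\ell\varepsilon^\nu)_{\nu>0}=(\tau\sigma^{2\nu-1})_{\nu>0}.$$

For the zero mode,
$$I_0=\ell+\sum_{j\ge1}c_{0j}\rho^{2j}\frac{1-\varepsilon^{2j}}{2j}$$
is definable, and $I_0\ge\frac9{16}\ell$. So $1/I_0$ and $\ell/I_0$ are tame by (T1).

Summing (3.5) over the modes, the energy of the annulus takes the form
$$B^{out}(\alpha)+B^{in}(\beta)-2\ell^{-1}\langle T\alpha,\beta\rangle_{\mathcal H_n}, \tag{3.6}$$
with tame quadratic forms $B^{out},B^{in}$ and a tame family of operators $T$.

**Step 4: eliminating the inner trace.** Let $S=B^{in}+\Lambda_n(\varepsilon\rho,a/\varepsilon)$, and identify forms with self-adjoint operators. The family $S$ is tame. The number $S(\beta)$ is the minimal energy on $\mathbb D$ with outer trace $0$ and trace $\beta$ on $|z|=\varepsilon$. Apply (3.3) and keep only the Dirichlet energy of the annulus. This gives
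$$S(\beta)\ge\frac12\sum_{\nu\ne0}|\nu||\beta_\nu|^2+\frac{|\beta_0|^2}{2\ell}, \tag{3.7}$$
where the last term is absent for odd $n$.

We claim that $\ell^{-1}S^{-1}$ is tame. For odd $n$ this follows from (3.7) and (T2).

For even $n$, let $e_0$ be the constant unit vector and $\Pi$ the projection onto $e_0^\perp$. Let $S'$ be the compression of $S$ to $e_0^\perp$. It is uniformly coercive, so $S'^{-1}$ is tame. Hence $\xi=e_0-S'^{-1}\Pi Se_0$ and the scalar $\kappa=S(\xi)$ are tame. Block inversion gives
$$S^{-1}=S'^{-1}\Pi+\kappa^{-1}\,\xi\otimes\xi .$$
By (3.7), $\kappa\ge1/(2\ell)$. So $(\ell\kappa)^{-1}$ is bounded and definable, hence tame. This proves the claim.

Minimizing the total energy over $\beta$ now gives
$$\Lambda_n(\rho,a)=B^{out}-\ell^{-1}\,T^*(\ell^{-1}S^{-1})T,$$
which is tame. $\square$

*Proof of Proposition 3.1.* Repeat the construction of Step 2 on $S^2$, with $\rho=1$ and $\delta\le\rho_0$. Lemma 3.2 now applies to clusters of every size, so (3.4) is tame near $a^0$. The diffeomorphisms are the identity on every $D_j$, so $\pi$ is a fixed operator.

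Adding $K|\pi(s)-y|^2$ gives a tame family of quadratic forms in $(s,y)$. It is uniformly coercive in $s$ by (2.6). By (T4), $Q(a,\cdot)$ is a tame family of quadratic forms on $\mathbb R^M$. It is definable by (T1). $\square$

## 4. The epiperimetric inequality

Let $i(j)$ be the index with $p_{i(j)}>0$ on $\overline D_j$. Choose open discs $D_j\Subset D_j'\Subset D_j''\Subset\{p_{i(j)}>0\}$, with the $D_j''$ pairwise disjoint. Define
$$\mathcal K=\{w\in H^1(S^2;\Sigma):\ w_l=0\text{ on }D_j\text{ whenever }l\ne i(j)\},$$
$$\pi_j(w)=\int\phi_j|w|,\qquad J_y(w)=F(w)+K|\pi(w)-y|^2 .$$

The set $\mathcal K$ is weakly closed and contains the geodesic between any two of its elements. The map $\pi$ is affine along these geodesics. For $v,w\in\mathcal K$, Bessel's inequality and (2.6) with $g_j=|v|-|w|$ give
$$|\pi(v)-\pi(w)|\le\|d(v,w)\|_{L^2},\qquad F(d(v,w))+K|\pi(v)-\pi(w)|^2\ge\tfrac12\|d(v,w)\|_{H^1}^2. \tag{4.1}$$
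Together with (2.3), this yields
$$J_y(\gamma_t)\le(1-t)J_y(v)+tJ_y(w)-\tfrac12t(1-t)\|d(v,w)\|_{H^1}^2. \tag{4.2}$$

By (2.6), $J_y$ is coercive, so it has a minimizer $w^y$ in $\mathcal K$. Take $w=w^y$ in (4.2), use $J_y(w^y)\le J_y(\gamma_t)$, divide by $1-t$, and let $t\to1$. We obtain
$$J_y(v)-J_y(w^y)\ge\tfrac12\|d(v,w^y)\|_{H^1}^2\qquad(v\in\mathcal K). \tag{4.3}$$

**Proposition 4.1.** There is a gauge $\Psi_0$ such that, for all $y$ near $\pi(p)$,
$$K|y-\pi(w^y)|\ge\Psi_0\big(|J_y(w^y)|\big).$$

*Proof.* Write $w=w^y$, $\eta=y-\pi(p)$, $c=K(y-\pi(w))$ and $f=\sum_jc_j\phi_j$.

**Step 1: $w$ is close to $p$.** Let $\xi=\pi(w)-\pi(p)$. By (2.2), (4.1) and minimality,
$$\tfrac12\|d(p,w)\|_{H^1}^2-K|\xi|^2+K|\xi-\eta|^2\le J_y(w)\le J_y(p)=K|\eta|^2 .$$
Thus $\frac12\|d(p,w)\|_{H^1}^2\le2K\xi\cdot\eta$. Since $|\xi|\le\|d(p,w)\|_{L^2}$, it follows that
$$\|d(p,w)\|_{H^1}+|c|\le C|\eta|,\qquad |J_y(w)|\le C|\eta|^2. \tag{4.4}$$

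**Step 2: the equations for $w$.** Fix $i$. Let $\chi\ge0$ be smooth and vanish on the discs $D_j$ with $i(j)\ne i$. For $t>0$ define
$$w_i^t=(\hat w_i+t\chi)^+,\qquad w_l^t=(w_l-t\chi)^+\quad(l\ne i).$$
Then $w^t\in\mathcal K$, $F(w^t)=F(\hat w_i+t\chi)$, and $\pi_j(w^t)=\pi_j(w)+t\int\phi_j\chi$. Minimality gives
$$-(\Delta+\mu)\hat w_i\ge f\qquad\text{outside }\bigcup_{i(j)\ne i}\overline D_j. \tag{4.5}$$

On $D_j''$, the function $g=p_{i(j)}-\hat w_{i(j)}$ therefore satisfies $-(\Delta+\mu)g\le|f|$ and $|g|=d(p,w)$. The local maximum principle and (4.4) give $g\le C|\eta|$ on $D_j'$.

So for small $\eta$, $w_{i(j)}$ has a positive lower bound on $D_j'$. Variations of both signs are then allowed there, and $-(\Delta+\mu)w_{i(j)}=f$ on $D'_j$.

Next let $\chi\ge0$ be supported outside all the $\overline D_j$, and replace only $w_i$ by $(w_i-t\chi)^+$. Since
$$F\big((w_i-t\chi)^+\big)\le F(w_i)-2t\int(\nabla w_i\cdot\nabla\chi-\mu w_i\chi)+O(t^2),$$
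we get $-(\Delta+\mu)w_i\le0$ there. With (4.5), this shows that $w\in\mathcal S(S^2\setminus\bigcup\overline D_j;\mu s)$.

By (F1) and (F2), $w$ is Lipschitz, and $Z=\{w=0\}$ is a finite graph in $S^2\setminus\bigcup D_j'$. It may include closed curves without vertices.

**Step 3: the number of vertices is bounded.** At most $M$ components of $S^2\setminus Z$ contain a disc $D_j$. On every other component, $|w|$ is a Dirichlet eigenfunction with eigenvalue $\mu$. By (2.5), the number of components is at most some $M'$ independent of $y$.

Discard the closed curves without vertices. If $\mathsf v>0$ vertices and $\mathsf e$ edges remain, Euler's formula gives $\mathsf v-\mathsf e+M'\ge2$. Also $2\mathsf e\ge3\mathsf v$. Hence $\mathsf v\le2M'$.

**Step 4: $w$ solves the linear problem.** Take the trivial line bundle over each component of $S^2\setminus Z$, and glue across every edge by a change of sign. The holonomy around a vertex of degree $m$ is $(-1)^m$. The resulting bundle thus extends to $L_a$, where $a$ lists the vertices of odd degree. Their number $n$ is even and at most $2M'$. The function $|w|$ on the components defines a section $s\in H^1(S^2;L_a)$.

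Near an interior point of an edge, $s=\pm(w_i-w_l)$ for two indices $i\ne l$. There $\hat w_i=-\hat w_l$, so (4.5) for $i$ and for $l$ gives $(\Delta+\mu)s=0$.

For each even $n\le2M'$, cover the compact set $(S^2\setminus\bigcup D_j')^n$ by finitely many balls $O$ from Proposition 3.1. (For $n=0$, $Q$ is just a quadratic form in $y$.) This gives a finite list of functions $Q$, independent of $y$.

Choose one whose ball contains $a$. In its trivializations, $s=\varsigma_j|w|$ on $D_j$, with $\varsigma_j=\pm1$. Put $\tilde y_j=\varsigma_jy_j$. Away from the vertices we have shown that
$$-(\Delta+\mu)s=K\sum_j(\tilde y_j-\pi_j(s))\phi_j .$$
By density, this holds against all test sections in $H^1(S^2;L_a)$. It is the Euler–Lagrange equation of (3.1). So $s$ is the minimizer, and
$$Q(a,\tilde y)=J_y(w). \tag{4.6}$$

**Step 5: the gradient of $Q$.** For $a'$ near $a$, let
$$\Phi_{a'}=\mathrm{id}+\sum_i\chi_i\,(a_i'-a_i).$$
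Here the cutoffs $\chi_i$ equal $1$ near $a_i$ and have disjoint supports inside $\bigcup O_b$. Pulling (3.1) back by $\Phi_{a'}$ gives a smooth family of coercive quadratic functionals on the fixed space $H^1(S^2;L_a)$. So $Q$ is smooth on $O^*\times\mathbb R^M$, and its first derivatives can be computed with the minimizing section held fixed.

With $s$ held fixed, the value of the functional at $(a',\tilde y)$ is $J_y(w\circ\Phi_{a'}^{-1})$. Since $w\circ\Phi_{a'}^{-1}\in\mathcal K$, this value is minimal at $a'=a$. Hence
$$\nabla_aQ(a,\tilde y)=0,\qquad|\nabla_yQ(a,\tilde y)|=2K|\tilde y-\pi(s)|=2|c|. \tag{4.7}$$

**Step 6: the gauge.** Since $|\pi(p)|\le1$, we may assume $|y|<2$. For each $Q$ in our list and each sign, apply (F4) to $\pm Q$ on
$$\{(a,y)\in O^*\times\mathbb R^M:\ |y|<2,\ \pm Q(a,y)>0\}.$$
Let $\omega(t)=t^{-1/2}+2\sum\varphi'(t)$, where the sum runs over the finitely many resulting functions $\varphi$.

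Near $0$, the function $\omega$ is continuous, definable and integrable, and it tends to $\infty$. So it is decreasing on some interval $(0,t_0]$. Put $\Psi_0=1/\omega$ there, set $\Psi_0(0)=0$, and extend by a constant beyond $t_0$. This is a gauge.

By (4.4), $|J_y(w)|<t_0$ for small $\eta$. If $J_y(w)\ne0$, then (4.6), (4.7) and (F4) give $\omega(|J_y(w)|)\,|c|\ge1$. If $J_y(w)=0$, there is nothing to prove. $\square$

*Proof of Theorem D.* For small $\delta$ we have $v\in\mathcal K$, and Proposition 4.1 applies to $y=\pi(v)$. Let $w=w^y$ and
$$G=F(v)-J_y(w)=J_y(v)-J_y(w).$$
By (4.3), $\|d(v,w)\|_{L^2}^2\le2G$. Proposition 4.1 and (4.1) then give $\Psi_0(|J_y(w)|)^2\le2K^2G$. By (2.1),
$$\Psi_0(|F(v)|/2)^2\le(2K^2+1)G. \tag{4.8}$$

Let $\gamma_t$ be the geodesic from $v$ to $w$. By (4.2), $F(\gamma_t)\le J_y(\gamma_t)\le F(v)-tG$. For $\kappa\in(0,1)$ take
$$h(r,\cdot)=r^\lambda\gamma_{\kappa(1-r)},$$
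which has trace $v$. By (2.4),
$$W(h)\le W(z)-\kappa G\int_0^1r^{2\lambda}(1-r)\,dr+2\kappa^2G\int_0^1r^{2\lambda+2}\,dr .$$
For small $\kappa=\kappa(\lambda)$, the right side is at most $W(z)-c(\lambda)G$ with $c(\lambda)>0$. Since $|F(v)|/2\ge|W(z)|$, (4.8) proves the theorem, with $\Psi$ a small multiple of $\Psi_0$. $\square$

## 5. Proofs of the main results

### Proof of Theorem A

By (F1), choose a link $p$ that is a subsequential limit of $v_r=u_r|_{S^2}$. Let $\lambda$ be its degree, and take $\delta,\Psi$ from Theorem D. Put
$$e(r)=N(r)-\lambda=W(u_r),$$
and let $z_r$ be the $\lambda$-homogeneous extension of $v_r$.

For blow-ups, let $I$ be a small interval $(0,r_0)$ and put $\eta(r)=r$. For limits at infinity, let $I=(r_0,\infty)$ with $r_0$ large and put $\eta(r)=0$. We shrink $I$ as needed.

**Almost minimality.** For $r\in I$ and every $h\in H^1(B_1;\Sigma)$ with trace $v_r$,
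$$e(r)\le W(h)+\eta(r). \tag{5.1}$$
At infinity this is minimality. For blow-ups we may assume $\int|\nabla h|^2\le N(r)\le C$.

In case (a), the rescaled metric is Euclidean up to $O(r^2)$, so the error is $O(r^2)$. In case (b), Lemma 2.1 bounds the error by $Cr^2\int_{B_1}(|u_r|^2+|h|^2)$. This is $O(r^2)$ by Poincaré's inequality, since $\|v_r\|_{L^2}=1$. In both cases (5.1) follows.

**The derivative of the frequency.** Below, norms and inner products are those of $L^2(S^2;\mathbb R^k)$. Put $b=(x\cdot\nabla u_r-\lambda u_r)|_{S^2}$ and $\beta=\langle b,v_r\rangle$. For almost every $r$,
$$rH'/H=\lambda+\beta,\qquad r\partial_rv_r=b-\beta v_r,\qquad\|b\|^2=\|r\partial_rv_r\|^2+\beta^2 .$$
Moreover,
$$rN'=\int_{S^2}|\nabla u_r|^2-(1+2\lambda+2\beta)N,$$
$$\int_{S^2}|\nabla u_r|^2=F(v_r)+\mu+\lambda^2+2\lambda\beta+\|b\|^2 .$$
Combining these identities and using $\beta^2-2\beta e\ge-e^2$, we get
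$$re'\ge(2\lambda+1)\big(W(z_r)-e\big)+\|r\partial_rv_r\|^2-e^2. \tag{5.2}$$

**A length estimate.** Put $E=e+(4\lambda+4)\eta$, which tends to $0$, and $X=W(z_r)-e+\eta$. Suppose that $\|v_r-p\|_{L^\infty}\le\delta$. Theorem D and (5.1) give $X\ge\Psi(|W(z_r)|)^2\ge0$. Since $|E-W(z_r)|\le X+(4\lambda+5)\eta$, (2.1) gives
$$\Psi(|E|/2)^2\le2X+(4\lambda+5)\eta .$$
By (5.2),
$$\begin{aligned}rE'&\ge X+(2\lambda+3)\eta+\|r\partial_rv_r\|^2-e^2\\&\ge\tfrac12\Psi(|E|/2)^2+\tfrac12\eta+\|r\partial_rv_r\|^2-e^2 .\end{aligned}$$
We have $e^2\le2E^2+C\eta^2$ and $t=o(\Psi(t))$. So, after shrinking $I$,
$$rE'\ge\tfrac14\Psi(|E|/2)^2+\|r\partial_rv_r\|^2\ge\Psi(|E|/2)\,\|r\partial_rv_r\| .$$

On $\{E=0\}$ we have $E'=0$ almost everywhere, so the first inequality gives $\partial_rv_r=0$ there. Consequently, on any $[r_1,r_2]\subset I$ on which $\|v_r-p\|_{L^\infty}\le\delta$,
$$\int_{r_1}^{r_2}\|\partial_rv_r\|\,dr\le\int_{E(r_1)}^{E(r_2)}\frac{dt}{\Psi(|t|/2)}. \tag{5.3}$$

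**Convergence.** By the compactness in (F1), there is $\delta'>0$ such that, after shrinking $I$, the bound $\|v_r-p\|\le\delta'$ implies $\|v_r-p\|_{L^\infty}\le\delta$ for $r\in I$. Since $E\to0$ and $1/\Psi$ is integrable, we can shrink $I$ again so that the right side of (5.3) is always less than $\delta'/2$.

Start at a radius in $I$ with $\|v_r-p\|<\delta'/2$. By continuity and (5.3), $\|v_r-p\|<\delta'$ throughout $I$, and the curve $r\mapsto v_r$ has finite length in $L^2$. Its limit must be $p$. By (F1), $u_r\to P=r^\lambda p$ locally uniformly.

Limits of zeros of $u_r$ are zeros of $P$. Conversely, any ball around a zero of $P$ contains points where two different components of $P$ are positive. The same is eventually true of $u_r$, so by connectedness $u_r$ vanishes somewhere in that ball. This proves the Hausdorff convergence. $\square$

### Proof of Theorem B

Suppose that links $p^j$ have distinct degrees $\lambda_j\to\lambda<\infty$. By (2.5), the number of nonzero components of $p^j$ is bounded, so we may take $k$ fixed.

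The maps $P^j=r^{\lambda_j}p^j$ satisfy $\int_{B_1}|\nabla P^j|^2=\lambda_j$. By homogeneity and (F1), a subsequence converges locally uniformly to $r^\lambda p$, with $\|p\|_{L^2}=1$. The inequalities defining $\mathcal S(\mathbb R^3;0)$ pass to the limit. So $p$ is a link, by Lemma 2.1.

Let $t_j=\lambda_j-\lambda$, which we may assume is nonzero. With $W$ and $F$ defined by $\lambda$,
$$W(P^j)=t_j,\qquad W(r^\lambda p^j)=\frac{\lambda_j(\lambda_j+1)-\mu}{2\lambda+1}=t_j+\frac{t_j^2}{2\lambda+1}.$$
For large $j$, apply Theorem D to $v=p^j$. Since $P^j$ is a minimizer with trace $p^j$, we obtain
$$\Psi(|t_j|/2)^2\le W(r^\lambda p^j)-W(P^j)=\frac{t_j^2}{2\lambda+1}.$$
This contradicts $t=o(\Psi(t))$. $\square$

### Proof of Corollary C

Let $B$ be a ball centred on $\{x_3=0\}$. Suppose that $u$ is even in $x_3$ and minimizes $\int_B|\nabla u|^2$ among functions with its boundary values that are nonnegative on $\{x_3=0\}$. Define
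$$U=\big(u^+,\ u^-1_{\{x_3>0\}},\ u^-1_{\{x_3<0\}}\big)\in H^1(B;\Sigma_3).$$
Then $|U|=|u|$, $|\nabla U|=|\nabla u|$ and $u=\hat U_1$.

Let $h\in H^1(B;\Sigma_3)$ have the same trace as $U$, and put
$$g(x',x_3)=-\tfrac12\big(\hat h_2(x',|x_3|)+\hat h_3(x',-|x_3|)\big).$$
Then $g=u$ on $\partial B$, and $g=h_1\ge0$ on $\{x_3=0\}$. By the minimality of $u$ and convexity,
$$\int_B|\nabla U|^2\le\int_B|\nabla g|^2\le\int_{B\cap\{x_3>0\}}|\nabla\hat h_2|^2+\int_{B\cap\{x_3<0\}}|\nabla\hat h_3|^2=\int_B|\nabla h|^2 .$$
So $U$ is a minimizer, and Theorems A and B apply. $\square$

## References

[AFL] L. Abatangelo, V. Felli, C. Léna, *On Aharonov–Bohm operators with two colliding poles*, arXiv:1612.04236.

[ACS] I. Athanasopoulos, L. Caffarelli, S. Salsa, *The structure of the free boundary for lower dimensional obstacle problems*, Amer. J. Math. 130 (2008).

[BD] C. Breiner, B. Dees, *On the possible orders of harmonic maps into Euclidean buildings*, arXiv:2604.16608.

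[CL] L. Caffarelli, F.-H. Lin, *An optimal partition problem for eigenvalues*, J. Sci. Comput. 31 (2007).

[CSV1] M. Colombo, L. Spolaor, B. Velichkov, *Direct epiperimetric inequalities for the thin obstacle problem and applications*, Comm. Pure Appl. Math. 73 (2020).

[CSV2] M. Colombo, L. Spolaor, B. Velichkov, *Almost everywhere uniqueness of blow-up limits for the lower dimensional obstacle problem*, Interfaces Free Bound. 23 (2021).

[CSV3] M. Colombo, L. Spolaor, B. Velichkov, *On the asymptotic behavior of the solutions to parabolic variational inequalities*, J. Reine Angew. Math. 768 (2020).

[CTV] M. Conti, S. Terracini, G. Verzini, *A variational problem for the spatial segregation of reaction-diffusion systems*, Indiana Univ. Math. J. 54 (2005).

[DSS] D. De Silva, O. Savin, H. Shahgholian, *Regularity of T-junctions in the optimal partition problem*, arXiv:2612.13914.

[DM] L. van den Dries, C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. 85 (1994).

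[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[FoS] M. Focardi, E. Spadaro, *An epiperimetric inequality for the thin obstacle problem*, Adv. Differential Equations 21 (2016).

[FrS1] F. Franceschini, O. Savin, *A note on the frequency gaps between integers in the thin obstacle problem*, arXiv:2412.13425.

[FrS2] F. Franceschini, O. Savin, *Solutions to the thin obstacle problem with non-2D frequency*, arXiv:2504.16486.

[GP] N. Garofalo, A. Petrosyan, *Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem*, Invent. Math. 177 (2009).

[GPS] N. Garofalo, A. Petrosyan, M. Smit Vega Garcia, *An epiperimetric inequality approach to the regularity of the free boundary in the Signorini problem with variable coefficients*, J. Math. Pures Appl. 105 (2016).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

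[HHT] B. Helffer, T. Hoffmann-Ostenhof, S. Terracini, *Nodal domains and spectral minimal partitions*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[K] K. Kurdyka, *On gradients of functions definable in o-minimal structures*, Ann. Inst. Fourier 48 (1998).

[NT] B. Noris, S. Terracini, *Nodal sets of magnetic Schrödinger operators of Aharonov–Bohm type and energy minimizing partitions*, Indiana Univ. Math. J. 59 (2010).

[OV] R. Ognibene, B. Velichkov, *Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems*, arXiv:2412.00781.

[SY1] O. Savin, H. Yu, *Contact points with integer frequencies in the thin obstacle problem*, arXiv:2103.04013.

[SY2] O. Savin, H. Yu, *Half-space solutions with 7/2 frequency in the thin obstacle problem*, arXiv:2109.06399.

[S] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

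[TW] C. Taubes, Y. Wu, *Topological aspects of Z/2Z eigenfunctions for the Laplacian on S²*, J. Differential Geom. 128 (2024).

[TT] H. Tavares, S. Terracini, *Regularity of the nodal set of segregated critical configurations under a weak reflection law*, Calc. Var. Partial Differential Equations 45 (2012).
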